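# Polynomial-Time List-Decodable Sparse Regression beyond Gaussian Designs using a Penalized Density Power Loss

Claude

*Autonomous unpublished manuscript*

## Abstract

We study linear regression when an adversary supplies a fixed fraction of the data, possibly a large majority. Existing polynomial-time list-decoding methods need a sum-of-squares certificate that the design is anti-concentrated. Certificates of constant degree have been available essentially only for rotation-invariant designs, and for product designs the best guarantee has been quasi-polynomial time. We show that no such certificate is needed. Our method minimizes a penalized density power loss over the relaxed moments of a mixture of regressions. It runs in polynomial time for every anti-concentrated design that satisfies a Poincaré inequality or has independent subexponential coordinates, and it does not need to know the design distribution. For a $k$-sparse coefficient in dimension $p$ it uses $\mathrm{poly}(k,\log p)$ observations. The anti-concentration condition is sharp. With a minority of outliers, the method attains the largest possible breakdown point for the continuous and discrete designs that we illustrate.

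## 1 Introduction

We work with the linear regression model (LRM)

$$y_i=x_i^T\beta+\xi_i, \tag{1.1}$$

in which the covariates $x_i\in\mathbb R^p$ are random, $\beta$ has at most $k\le p$ non-zero entries, and $|\xi_i|\le\sigma$. Only a fraction $\alpha$ of the observations, the *inliers*, obey (1.1). An adversary chooses the rest. For $\alpha\le1/2$ the coefficient is not identifiable, so one asks for a short list of vectors, one of which is close to $\beta$. This is the regression case of list-decodable learning (Charikar et al., 2017). For $\alpha>1/2$, selecting from such a list gives a high-breakdown estimator in the tradition of Rousseeuw (1984).

Statistically, the problem calls for an *anti-concentrated* design, one that puts little mass on every thin slab. The polynomial-time algorithms of Karmalkar et al. (2019) and Raghavendra and Yau (2020) demand more: the slab bound must have a sum-of-squares proof of constant degree. Such proofs were found for Gaussian and other rotation-invariant laws, and their affine images (see also Bakshi and Kothari, 2021). Bakshi et al. (2024) went beyond rotational symmetry, reaching bounded product laws and uniform laws on $\ell_q$ balls, at the price of quasi-polynomial time. As far as we know, polynomial-time list decoding has remained open for strongly log-concave designs, and even for the uniform law on a cube.

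Upper bounds on moments are much better understood. They are certifiable for all Poincaré laws (Kothari et al., 2018) and all subgaussian laws (Diakonikolas et al., 2025). However, regression methods that use only moment bounds tolerate a small fraction of outliers (Klivans et al., 2018), or require the data to arrive in batches (Das et al., 2023). Recent work on efficient robust regression gives finer results for Gaussian designs (Adil et al., 2026; Diakonikolas et al., 2026).

Our starting point is the penalized density power divergence (DPD) regression of Ghosh and Majumdar (2018), which builds on Basu et al. (1998). There each observation enters the loss through a power of its fitted density, which bounds its influence, and a penalty shapes the minimizer. That loss is not convex in $\beta$, and its minimization starts from a robust pilot fit.

In this paper, we apply the same idea to a *mixture* of regressions, for which a fractional power gives a convex problem, and we choose a penalty that spreads the mixture over many directions. For the designs above, a spread mixture predicts almost the same response distribution at almost every inlier covariate. It therefore fits the inliers poorly, as their responses are anti-concentrated. Anti-concentration is used here along a single true direction, so it never has to be certified. Moving mass to that direction would lower the loss, and only the penalty can prevent the move. The minimizer must therefore be correlated with the true direction.

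This yields a polynomial-time list decoder whenever the largest slab probability is below $\alpha$ (Theorem 4.4). With a fraction $\epsilon$ of the sample replaced, it yields a single estimate whenever that probability is below $1-2\epsilon$ (Theorem 4.5). Neither condition can be weakened in general.

Several ingredients come from earlier work. Polynomial approximations of a narrow kernel, and convex objectives that force a relaxed solution to be diverse, appear in Karmalkar et al. (2019) and Raghavendra and Yau (2020). Comparison with a point mass is the classical optimality argument for mixtures (Lindsay, 1983). The moment bound under a Poincaré inequality is due to Kothari et al. (2018), and variance bounds through expected derivatives are standard (Adamczak and Wolff, 2015). We extract directions from tensors as in agnostic learning (Diakonikolas et al., 2021a), and relax sparsity as in Balakrishnan et al. (2017).

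**Structure of the paper.** Section 2 defines the model, the loss and the algorithm. Section 3 studies the influence of a point mass on the loss. Section 4 states the recovery guarantees, Section 5 applies them to specific designs, and Section 6 concludes. All proofs are in the Appendix.

**Notation.** We write $\|\cdot\|$ for the Euclidean norm of a vector, $\|\cdot\|_0$ for its number of non-zero entries, and $\|\cdot\|_F$, $\|\cdot\|_1$ for the entrywise $\ell_2$ and $\ell_1$ norms of a tensor. For polynomials, $g\preceq g'$ means that $g'-g$ is a sum of squares. Throughout, $p\ge3$.

## 2 Model formulation

Fix $\alpha,\rho,s\in(0,1]$, $K\ge1$ and $\pi_0\in(0,\alpha)$. A *constant* is a quantity that depends only on these five numbers. We make the following assumptions.

**(A0)** The clean covariates $x_1,\dots,x_N$ are independent copies of a centered random vector $x$, and their responses satisfy (1.1). After seeing them, the adversary retains a set $G$ with $|G|\ge\rho N$ and adds arbitrary points. We observe the resulting $n$ points in arbitrary order, and $|G|\ge\alpha n$.

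**(A1)** The concentration function
$$Q(s)=\sup_{\|v\|=1,\ t\in\mathbb R}P(|v^Tx-t|\le s)$$
satisfies $Q(s)\le\rho\pi_0$.

**(A2)** At least one of the following holds.

- (a) $\operatorname{Var}g(x)\le K^2E\|\nabla g(x)\|^2$ for all smooth $g$.
- (b) $x=Wz$, where $W$ has operator norm at most one and $z$ has independent centered coordinates with $E|z_l|^j\le K^jj!$ for all $j\ge1$.

The usual list-decodable model has $\rho=1$. Replacement of a fraction $\epsilon$ of the sample corresponds to $N=n$ and $\alpha=\rho=1-\epsilon$. The errors $\xi_i$ may be adversarial. Unbounded errors are covered by taking $\sigma$ to be a quantile and lowering $\alpha$ and $\rho$ accordingly. Together, (A1) and (A2) require the covariance of $x$ to be well conditioned, as it is after whitening by a constant-factor approximation.

### 2.1 Penalized density power loss

For a model density $f$ and an exponent $a>0$, the DPD estimator minimizes

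$$\int f^{1+a}-\Big(1+\frac1a\Big)\frac1n\sum_i f^a(y_i\mid x_i).$$

We keep the data term, cap it, and replace the integral by a penalty. For $a\in(0,1)$, put

$$\psi(u)=\min(u,1)^a,\qquad u\ge0.$$

The working error density is a polynomial imitation of a narrow bump. For even $D$, let

$$\Omega_D(r)=\sum_{j=0}^{D/2}\frac{(r/8K)^{2j}}{(2j)!}.$$

**Lemma 2.1.** *For every $\eta\in(0,1)$ there are an even $D\ge2$ and a polynomial $q\ge0$ of degree at most $D$ such that*

$$q(r)\ge1-\eta\quad(|r|\le s/4),\qquad q(r)\le\mathbf 1\{|r|\le s/2\}+\eta\,\Omega_D(r)\quad(r\in\mathbb R).$$

A mixture of regressions assigns to a point $(x,r)$ the average of $q(r-v^Tx)$ over a mixing law for $v$. This average involves only finitely many moments of the law, and we relax them.

Given $\bar k\ge1$, let $\mathcal M$ be the set of linear functionals $\widetilde E$ on polynomials of degree at most $2D$ in $v\in\mathbb R^p$ such that

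- $\widetilde E1=1$, and $\widetilde Eg^2\ge0$ whenever $\deg g\le D$;
- $\widetilde E\|v\|^{2j}\le1$ and $\|\widetilde Ev^{\otimes j}\|_1\le\bar k^{j/2}$ for $1\le j\le D$.

This set is convex and compact. It contains evaluation at $0$ and evaluation at every $\bar k$-sparse unit vector. Write

$$T_j=\widetilde Ev^{\otimes j},\qquad \|T\|^2=\sum_{j=1}^{2D}\|T_j\|_F^2 .$$

Given a current fit $b$ and a scale $\widehat\Delta>0$, put $r_i=(y_i-x_i^Tb)/\widehat\Delta$ and $f_i=\widetilde E\,q(r_i-v^Tx_i)$. Non-negative univariate polynomials are sums of squares, so $f_i\ge0$. Our objective is the convex function

$$L(\widetilde E)=-\frac1n\sum_{i=1}^n\psi(f_i)+\lambda\|T\|^2,\qquad\widetilde E\in\mathcal M. \tag{2.1}$$

### 2.2 Computational Algorithm

The algorithm uses two subroutines. Their tuning parameters are fixed at the end of this section.

**Step$(b,\widehat\Delta)$.**

1. Minimize (2.1) to within $\gamma\theta/4$.
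2. Unfold each resulting $T_j$ into a $p\times p^{j-1}$ matrix $U_j$, and form $B=\sum_{j=1}^{2D}U_jU_j^T$.
3. In an orthonormal eigenbasis of $B$, take each $u$ whose eigenvalue is at least $4\chi^2$. Keep its $\lceil(k+\|b\|_0)/\chi^2\rceil$ largest entries in absolute value, and call the result $u'$.
4. Return all the vectors $b\pm\chi\widehat\Delta u'$.

**Prune$(\mathcal B,\tau)$.**

1. For $b\in\mathcal B$, let $S_b=\{i:|y_i-x_i^Tb|\le(A+1)\tau\}$.
2. Find a probability measure $w$ on $\mathcal B$ that maximizes $n^{-1}\sum_i\psi(w\{b:i\in S_b\})$ to within $\gamma\theta_0/2$.
3. Put $\tau_1=(A+2)\tau/s$. Call $b\in\mathcal B$ *heavy* if the closed ball of radius $2\tau_1$ around it has $w$-mass at least $\zeta$.
4. Return a maximal set of heavy points whose pairwise distances exceed $4\tau_1$.

**Algorithm 1.** The inputs are the data, $k$, $\sigma>0$ and a bound $R\ge\|\beta\|$. Set $\mathcal L=\{0\}$. While $\omega R\ge8\sigma/s$, do the following.

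1. Set $\mathcal B=\mathcal L$ and $\mathcal G=\{R(1+s/8A)^{-j}:j\ge0\}\cap[\omega R,R]$.
2. Repeat $h$ times: add to $\mathcal B$ the outputs of Step$(b,\widehat\Delta)$ for all current $b\in\mathcal B$ and all $\widehat\Delta\in\mathcal G$.
3. Truncate every vector of $\mathcal B$ to its $k$ largest entries in absolute value.
4. Set $\mathcal L=\text{Prune}(\mathcal B,2\omega R)$, then halve $R$.

Return $\mathcal L$.

**Choice of the tuning parameters.** We choose them in the following order.

1. Set
$$\zeta=\frac{\alpha-\pi_0}5,\qquad\delta=\frac\zeta4,\qquad\pi_1=\pi_0+\zeta,\qquad\pi_2=\pi_0+3\zeta,$$
$$A=4K\log\frac6{\rho\delta},\qquad\omega=\frac s{20(A+2)}.$$
These values satisfy
$$\pi_2<\alpha(1-\delta)^2,\qquad\frac{\pi_1+2\delta}{1-\delta}\le\pi_2-\zeta. \tag{2.2}$$
2. Choose $a\in(0,1)$ with $\pi_2^{1-a}<\alpha(1-\delta)^2$. Take $\gamma$ and $\theta_0$ from Lemma 3.1 below.
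3. Take $q$ and $D$ from Lemma 2.1 with $\eta=\delta e^{-A}$. Let $C_q$ bound $|q^{(j)}(r)|/j!$ for $j\le D$ and $|r|\le A+1$, and take $C_D$ from Lemma 3.2 below. Choose $\lambda\ge2$ with
$$DC_q\rho^{-1}(2C_D+1)^{1/2}\lambda^{-1/4}\le\delta. \tag{2.3}$$
4. Set $\theta=\min\{\theta_0,\gamma/(8D\lambda)\}$ and $\chi=\gamma/(16\lambda\sqrt D)$. Choose an integer $h$ with $(1-\chi^2/2)^{h/2}\le\omega$, and put $\bar k=\lceil2k(2+\chi^{-2})^h\rceil$.

All of these are constants, except that $\bar k=O(k)$.

## 3 Influence analysis

Suppose we move a small mass $\vartheta$ of the mixture to one coefficient vector, which gives the $i$th observation the fitted value $g_i\ge0$. For $0<f_i<1$, the derivative of $\psi(f_i)$ at $\vartheta=0$ is $af_i^{a-1}(g_i-f_i)$. This is at least $-a$, whatever the observation is. It is large and positive when a poorly fitted point becomes well fitted. The first lemma turns this asymmetry into a bound.

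**Lemma 3.1.** *There are constants $\gamma,\theta_0\in(0,1/2]$ with the following property. Let $f_i,g_i\ge0$ for $i\le n$. Suppose a set $H$ satisfies*

$$|H|\ge\alpha(1-\delta)n,\qquad g_i\ge1-\delta\ \ (i\in H),\qquad\frac1{|H|}\sum_{i\in H}f_i\le\pi_2 .$$

*Then, for all $0<\vartheta\le\theta_0$,*

$$\frac1n\sum_{i=1}^n\big[\psi((1-\vartheta)f_i+\vartheta g_i)-\psi(f_i)\big]\ge\gamma\vartheta .$$

The second lemma shows that the covariates have little influence on the predictions of a mixture with a small penalty. For $\widetilde E\in\mathcal M$, write $F_j(x)=\widetilde E(v^Tx)^j$.

**Lemma 3.2.** *Assume (A2). Then*

$$E(v^Tx)^{2j}\preceq(2j)!\,(2K)^{2j}\|v\|^{2j}\qquad(j\ge0). \tag{3.1}$$

*Moreover, there is $C_D$, depending only on $D$ and $K$, such that every $\widetilde E\in\mathcal M$ satisfies*

$$\operatorname{Var}F_j(x)\le C_D\|T\|\qquad(1\le j\le D). \tag{3.2}$$

## 4 Recovery and Breakdown Properties in Ultrahigh Dimensions

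Section 4.1 isolates the properties of the clean sample that we need, and analyzes the two subroutines. Section 4.2 gives the guarantees for the full algorithm.

### 4.1 Background and preliminary results

**Proposition 4.1.** *Assume (A0)–(A2) and $N\ge C(k\log p)^C$ for a large enough constant $C$. With probability at least $1-1/p$, the following hold for every admissible $G$, every $\bar k$-sparse unit vector $v$, every $t\in\mathbb R$ and every $\widetilde E\in\mathcal M$:*

$$\#\{i\in G:|v^Tx_i-t|\le s\}\le\pi_1|G|, \tag{4.1}$$

$$\#\{i\in G:|v^Tx_i|>A\}\le\delta|G|, \tag{4.2}$$

$$\frac1N\sum_{i=1}^N\big(F_j(x_i)-EF_j(x)\big)^2\le C_D\|T\|+\lambda^{-1/2}\qquad(1\le j\le D). \tag{4.3}$$

*The sum in (4.3) runs over the clean sample.*

The next two results are deterministic, given (4.1)–(4.3).

**Proposition 4.2.** *Let $k+\|b\|_0\le\bar k$ and $\Delta=\|\beta-b\|\ge8\sigma/s$. Suppose $\Delta\le\widehat\Delta\le(1+s/8A)\Delta$. Then some output $b'$ of* Step$(b,\widehat\Delta)$ *satisfies*

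$$\|\beta-b'\|^2\le(1-\chi^2/2)\Delta^2 .$$

**Proposition 4.3.** *Let $\tau\ge\sigma$, and let $\mathcal B$ be a finite set of $k$-sparse vectors, one of which is within $\tau$ of $\beta$. Then* Prune$(\mathcal B,\tau)$ *returns at most $1/\zeta$ vectors, one of which is within $5(A+2)\tau/s$ of $\beta$.*

### 4.2 Recovery properties

**Theorem 4.4.** *Assume (A0)–(A2) and $N\ge C(k\log p)^C$. With probability at least $1-1/p$ over the clean covariates, the following holds for every $k$-sparse $\beta$ with $\|\beta\|\le R$, all errors bounded by $\sigma$, and every adversary. Algorithm 1 returns at most $5/(\alpha-\pi_0)$ vectors, and one of them satisfies*

$$\|\widehat\beta-\beta\|\le\frac{160(A+2)}{s^2}\,\sigma .$$

*The running time is polynomial in $p$, the input length and $\log(2+R/\sigma)$. The constant $C$ and the degree of the polynomial depend only on $(\alpha,\rho,\pi_0,s,K)$.*

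**Remark 4.1.** The choice $k=p$ gives dense regression. For small $k$, the dimension may grow exponentially in a power of $N$. For noiseless data, any $\sigma>0$ is a valid input, so the running time is polynomial in the number of correct digits.

**Theorem 4.5.** *Assume (A2) and $Q(s)\le Q_0<1-2\epsilon$, with $Q_0>0$. An adversary replaces at most $\epsilon n$ of $n$ clean observations, in both covariates and responses. There is $C=C(\epsilon,Q_0,s,K)$ such that, if $n\ge C(k\log p)^C$, a polynomial-time algorithm with the same inputs returns a single $\widehat\beta$ with $\|\widehat\beta-\beta\|\le C\sigma$, with probability at least $1-2/p$.*

**Remark 4.2.** Suppose a hyperplane $\{v^Tx=0\}$, with $v$ a $k$-sparse vector, has probability $Q_*$. The coefficients $0$ and $Rv$ then give different responses on a fraction of about $1-Q_*$ of the sample. If $\epsilon>(1-Q_*)/2$, the adversary can produce the same data from either coefficient, by changing half of those responses. So no estimator has breakdown point above $(1-Q_*)/2$.

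## 5 Illustrations

We illustrate the theorems on three classes of designs. The last two columns give the ranges covered in polynomial time.

| Design | Bound on $Q(s)$ | List decoding ($\rho=1$) | Single estimate |
|---|---|---|---|
| Independent subexponential coordinates with densities at most $M$ | $2\sqrt2Ms$ | every $\alpha>0$ | $\epsilon<1/2$ |
| Isotropic log-concave, with bounded Poincaré constant | $2s$ | every $\alpha>0$ | $\epsilon<1/2$ |
| Independent coordinates, uniform on $m$ equally spaced points | $1/m$ for small $s$ | $\alpha>1/m$ | $\epsilon<(1-1/m)/2$ |

### 5.1 Continuous designs

The first row uses the fact that every unit projection has density at most $\sqrt2M$ (Rudelson and Vershynin, 2015). It includes the cube. The second uses the fact that an isotropic log-concave density on the line is at most one (Lovász and Vempala, 2007).

The second row includes isotropic strongly log-concave laws (Brascamp and Lieb, 1976) and all normalized $\ell_q$ balls (Sodin, 2008; Latała and Wojtaszczyk, 2008). Any dimension-free bound in the problem of Kannan et al. (1995) extends it to all isotropic log-concave laws. We do not use such a bound.

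In both rows we may take $s$ proportional to $\alpha$. The list then has size $O(1/\alpha)$, and the error is $O(\sigma\alpha^{-2}\log(2/\alpha))$.

### 5.2 Discrete designs

Let the coordinates be uniform on $m\ge2$ centered points with unit spacing. If some $|v_l|>2s$, then conditioning on the other coordinates shows that a slab of half-width $s$ has probability at most $1/m$. Otherwise the Berry–Esseen theorem bounds that probability by $O(s)$. Hence $Q(s)\le1/m$ for small $s$.

Both ranges in the last row are optimal. For the single estimate, apply Remark 4.2 to the hyperplane on which the first two coordinates agree, assuming $k\ge2$.

For list decoding we use the construction of Karmalkar et al. (2019). Draw $y$ independently of $x$, from the law of one coordinate. For every $l$, the points whose response equals their $l$th coordinate make up about $1/m$ of the data. They form a clean noiseless sample whose coefficient is the $l$th basis vector. If $\alpha<1/m$, all $p$ explanations are admissible, so a successful list needs order $p$ entries.

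The earlier polynomial-time result for discrete product designs assumed that all entries of $\beta$ have equal magnitude (Karmalkar et al., 2019). Theorem 4.4 needs no such assumption. For random signs, Theorem 4.5 attains the optimal breakdown point $1/4$. The threshold of $\ell_1$ regression for that design is below $0.239$, even with clean covariates (Dwork et al., 2007; see Karmalkar and Price, 2019), although $\ell_1$ regression needs far fewer observations.

## 6 Conclusion

A penalized density power loss removes the need for anti-concentration certificates in list-decodable regression. For Poincaré and product designs, a bound on slab probabilities suffices for polynomial-time recovery.

The result has limitations. The exponents and constants are large, and we make no claim of practical speed. Some growth of the exponent as $\alpha\to0$ is unavoidable for statistical query algorithms, even with Gaussian designs (Diakonikolas et al., 2021b). Our error bound has a worse dependence on $\alpha$ than the $O(\sigma/\alpha)$ known in the Gaussian case. We also require a well-conditioned design and construct no certificate, so the clustering applications of Bakshi et al. (2024) are not covered. Extending the method to an arbitrary unknown covariance is the natural next problem.

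## A Proofs of the Results of Sections 2–4

### A.1 Proof of Lemma 2.1

We use the theorem of Bernstein (1924): for every $c>0$, each bounded continuous function on $\mathbb R$ is a limit of polynomials in the norm $\sup_r|g(r)|e^{-c|r|}$.

Let $\kappa$ equal $1$ for $|r|\le s/4$, equal $0$ for $|r|\ge s/2$, and be linear in between. Choose a polynomial $P$ with $|P-\kappa|\le(\eta/4)\cosh(r/16K)$, and put $q=P^2$.

For $|r|\le s/4$ we have $P\ge1-\eta/2$, so $q\ge1-\eta$. Since $\cosh^2(u/2)\le\cosh u$, we have everywhere

$$q(r)\le\kappa(r)^2+\tfrac34\eta\cosh(r/8K).$$

Fix an even $D_0>\deg q$. Outside a compact interval, $q\le\eta\Omega_{D_0}$. On that interval, $\Omega_D\ge\frac34\cosh(r/8K)$ for all large $D$. As $\Omega_D$ increases with $D$, any large even $D$ works. ∎

### A.2 Proof of Lemma 3.1

Put $u_i=\min(f_i,1)$ and $g=1-\delta$, and define

$$J_\vartheta(u)=\big((1-\vartheta)u+\vartheta g\big)^a-\big((1-\vartheta)u\big)^a=\int_0^{\vartheta g}a\big((1-\vartheta)u+t\big)^{a-1}dt.$$

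The integral shows that $J_\vartheta$ is non-negative, decreasing and convex on $[0,1]$. For every $i$,

$$\psi\big((1-\vartheta)f_i+\vartheta g_i\big)\ge\big((1-\vartheta)u_i+\vartheta g\mathbf 1\{i\in H\}\big)^a .$$

Since $\psi(f_i)=u_i^a\le1$, the $i$th summand in the lemma is at least $(1-\vartheta)^a-1+\mathbf 1\{i\in H\}J_\vartheta(u_i)$. By Jensen's inequality, the average of the summands is at least

$$(1-\vartheta)^a-1+\alpha(1-\delta)J_\vartheta(\pi_2).$$

This function of $\vartheta$ vanishes at zero. Its derivative there is $a\{\alpha(1-\delta)^2\pi_2^{a-1}-1\}$, which is positive by the choice of $a$. ∎

### A.3 Proof of Lemma 3.2

Write $m_j(v)=E(v^Tx)^j$. Expectations and products of sums of squares are again sums of squares.

*Proof of (3.1) under (A2)(a).* A Poincaré law has moments of all orders. The map $g\mapsto K^2E\|\nabla g\|^2-\operatorname{Var}g$ is a positive semidefinite quadratic form in the coefficients of a polynomial $g$. Applying it to $g(x)=(v^Tx)^j$ gives

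$$m_{2j}\preceq m_j^2+K^2j^2\|v\|^2m_{2j-2}.$$

In particular, $m_2\preceq K^2\|v\|^2$, because $m_1=0$. If $Y,Y'$ are independent copies of $v^Tx$, then

$$m_2m_{2j-2}-m_j^2=\tfrac12E\big(Y{Y'}^{j-1}-Y'Y^{j-1}\big)^2\succeq0.$$

Therefore $m_{2j}\preceq K^2(j^2+1)\|v\|^2m_{2j-2}$. Since $j^2+1\le2j(2j-1)$, induction gives (3.1).

*Proof of (3.1) under (A2)(b).* Put $w=W^Tv$, and let $z'$ be an independent copy of $z$. The binary form $(X-Y)^{2j}-X^{2j}+2jX^{2j-1}Y$ is non-negative by convexity, so it is a sum of squares. Substituting $X=w^Tz$ and $Y=w^Tz'$, and taking expectations, gives

$$m_{2j}\preceq E\big(w^T(z-z')\big)^{2j}=(2j)!\sum_{|\mathbf e|=j}\prod_l\frac{w_l^{2e_l}E(z_l-z_l')^{2e_l}}{(2e_l)!}.$$

Here $\mathbf e$ runs over multi-indices, and odd powers have vanished by symmetry. We have $E(z_l-z_l')^{2e}\le(2K)^{2e}(2e)!$ and

$$\sum_{|\mathbf e|=j}\prod_lw_l^{2e_l}\preceq\|w\|^{2j}\preceq\|v\|^{2j}.$$

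This proves (3.1).

*A variance inequality.* We claim that every polynomial $g$ of degree at most $D$ satisfies

$$\operatorname{Var}g(x)\le C'\sum_{l=1}^D\|E\nabla^lg(x)\|_F^2,\qquad C'=C'(D,K). \tag{A.1}$$

Under (a), apply $Eg^2\le(Eg)^2+K^2E\|\nabla g\|^2$ successively to the partial derivatives of $g$.

Under (b), composition with $W$ does not increase the right side of (A.1), so we may take $x=z$. Define the Appell polynomials of $z_l$ by $P_{l,0}=1$ and, for $e\ge1$,

$$P_{l,e}'=eP_{l,e-1},\qquad EP_{l,e}(z_l)=0.$$

Put $P_{\mathbf e}(z)=\prod_lP_{l,e_l}(z_l)$. These products form a basis of the polynomials, and $E\partial^{\mathbf e'}P_{\mathbf e}=\mathbf e!\,\mathbf 1\{\mathbf e=\mathbf e'\}$. Hence

$$g=\sum_{|\mathbf e|\le D}\frac{E\partial^{\mathbf e}g}{\mathbf e!}\,P_{\mathbf e}.$$

By independence, terms whose multi-indices have different supports are orthogonal. Each support carries at most $D^D$ terms, and $EP_{\mathbf e}^2$ is bounded in terms of $D$ and $K$. The Cauchy–Schwarz inequality within each support gives (A.1).

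*Proof of (3.2).* For $1\le l\le j\le D$,

$$E\nabla^lF_j=\frac{j!}{(j-l)!}\,\widetilde E\big[m_{j-l}(v)\,v^{\otimes l}\big].$$

Let $U$ be a tensor with $\|U\|_F=1$. Positivity of $\widetilde E$ gives the Cauchy–Schwarz inequality

$$\big(\widetilde E[m_{j-l}\langle U,v^{\otimes l}\rangle]\big)^2\le\widetilde E[m_{j-l}^2]\,\langle U\otimes U,T_{2l}\rangle\le\widetilde E[m_{j-l}^2]\,\|T\|.$$

Also $m_{j-l}^2\preceq m_{2(j-l)}$. By (3.1) and the constraints defining $\mathcal M$, it follows that $\widetilde E[m_{j-l}^2]\le(2D)!(2K)^{2D}$. Take the supremum over $U$ and apply (A.1). ∎

### A.4 Proof of Proposition 4.1

For a unit vector $v$, (3.1) gives $E\cosh(v^Tx/4K)\le\sum_j4^{-j}=4/3$. Hence

$$P(|v^Tx|>A)\le\tfrac83e^{-A/4K}\le\rho\delta/2.$$

Slabs of arbitrary width and position with a $\bar k$-sparse normal form a class of VC dimension $O(\bar k\log p)$. By the VC inequality, their empirical and true probabilities differ by at most $\rho\delta/2$, with probability at least $1-1/(2p)$. Since $|G|\ge\rho N$, this gives (4.1) and (4.2).

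For (4.3), put $Y_j=x^{\otimes j}-Ex^{\otimes j}$, so that $F_j(x)-EF_j=\langle T_j,Y_j\rangle$. Let $e_j$ be the largest absolute difference between an entry of $E[Y_j\otimes Y_j]$ and its sample average. The left side of (4.3) is at most

$$\operatorname{Var}F_j+\|T_j\|_1^2e_j\le C_D\|T\|+\bar k^De_j .$$

By (3.1) and Hölder's inequality, each entry of $Y_j\otimes Y_j$ has $L^w$ norm at most $C''w^{2D}$ for $w\ge2$. By the Marcinkiewicz–Zygmund inequality, its centered sample average has $L^w$ norm at most $C''w^{2D+1/2}N^{-1/2}$, after enlarging the constant $C''$.

Take $w$ to be a large constant multiple of $\log p$. Markov's inequality and a union bound over at most $Dp^{2D}$ entries give

$$\max_{j\le D}e_j=O\big((\log p)^{2D+1/2}N^{-1/2}\big)$$

with probability at least $1-1/(2p)$. For the stated $N$, this is at most $\bar k^{-D}\lambda^{-1/2}$. ∎

### A.5 Proof of Proposition 4.2

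Let $\widetilde E$ be the approximate minimizer found by Step, with associated $T$, $F_j$ and $f_i$. Put

$$v_*=\frac{\beta-b}\Delta,\qquad z_i=v_*^Tx_i,\qquad H=\{i\in G:|z_i|\le A\}.$$

The unit vector $v_*$ is $\bar k$-sparse, so $|H|\ge(1-\delta)|G|$ by (4.2). For $i\in H$,

$$|r_i-z_i|\le A\Big(1-\frac\Delta{\widehat\Delta}\Big)+\frac\sigma{\widehat\Delta}\le\frac s4. \tag{A.2}$$

*The minimizer is spread.* The data term of (2.1) lies in $[-1,0]$, and evaluation at $0$ has zero penalty. Hence

$$\|T\|^2\le2/\lambda\le1. \tag{A.3}$$

*The minimizer fits the inliers poorly.* For a univariate polynomial $g$ of degree at most $D$, define

$$\mathcal A(g)=E_x\widetilde E\,g(v^Tx).$$

Then $\mathcal A(1)=1$, and $\mathcal A(g)\ge0$ whenever $g\ge0$. Consider the univariate polynomial

$$\bar q(u)=\frac1{|G|}\sum_{i\in H}q(r_i-u).$$

By (A.2), $|r_i-u|\le s/2$ implies $|z_i-u|\le s$. Lemma 2.1, the bound (4.1) in the direction $v_*$, and convexity of $\Omega_D$ give, for all real $u$,

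$$\bar q(u)\le\pi_1+\frac\eta2\big\{\Omega_D(2A+2)+\Omega_D(2u)\big\}.$$

We have $\Omega_D(2A+2)\le e^A$. By (3.1), $\mathcal A(\Omega_D(2\,\cdot))\le\sum_j4^{-j}\le e^A$. Since $\eta=\delta e^{-A}$, we obtain

$$\mathcal A(\bar q)\le\pi_1+\delta. \tag{A.4}$$

Taylor's formula gives

$$f_i=\sum_{j=0}^D(-1)^j\frac{q^{(j)}(r_i)}{j!}F_j(x_i).$$

Replacing $F_j(x_i)$ by $EF_j(x)$ turns this expression into $\mathcal A(q(r_i-\cdot))$. As $|r_i|\le A+1$ on $H$,

$$\frac1{|G|}\sum_{i\in H}f_i\le\mathcal A(\bar q)+\frac{C_q}{|G|}\sum_{j=1}^D\sum_{i\in G}|F_j(x_i)-EF_j(x)|.$$

By the Cauchy–Schwarz inequality, (4.3) and (A.3), the last term is at most the left side of (2.3), hence at most $\delta$. Combining this with (A.4) and (2.2),

$$\frac1{|H|}\sum_{i\in H}f_i\le\frac{\pi_1+2\delta}{1-\delta}\le\pi_2. \tag{A.5}$$

*The minimizer is correlated with $v_*$.* Define $\widetilde E'\in\mathcal M$ by

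$$\widetilde E'g=(1-\theta)\widetilde Eg+\theta g(v_*).$$

Its fitted values are $(1-\theta)f_i+\theta g_i$, where $g_i=q(r_i-v_*^Tx_i)$. We have $g_i\ge0$ for every observation, and $g_i\ge1-\delta$ on $H$ by (A.2). By (A.5) and Lemma 3.1, passing to $\widetilde E'$ lowers the data term by at least $\gamma\theta$.

Put $\Gamma=\sum_{j=1}^{2D}\langle T_j,v_*^{\otimes j}\rangle$. The penalty rises by at most

$$2\lambda\theta(1-\theta)\Gamma+2D\lambda\theta^2\le2\lambda\theta(1-\theta)\Gamma+\gamma\theta/4.$$

The total change is at least $-\gamma\theta/4$, by approximate optimality. Therefore $\Gamma\ge\gamma/(4\lambda)$.

*Rounding.* We have

$$\Gamma\le\sum_j\|U_j^Tv_*\|\le(2D\,v_*^TBv_*)^{1/2},$$

so $v_*^TBv_*\ge8\chi^2$. Eigenvalues below $4\chi^2$ contribute at most $4\chi^2$ to this quadratic form. Since $\operatorname{tr}B=\|T\|^2\le1$, one of the selected eigenvectors satisfies $|u^Tv_*|\ge2\chi$.

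Let $k'=k+\|b\|_0$. The discarded entries of $u$ are at most $\chi/\sqrt{k'}$ in absolute value, and $\|v_*\|_1\le\sqrt{k'}$. Thus $|u'^Tv_*|\ge\chi$ and $\|u'\|\le1$. Put $\varphi=\widehat\Delta/\Delta\in[1,9/8]$. For the appropriate sign,

$$\|\beta-b'\|^2\le\Delta^2\{1-\chi^2(2\varphi-\varphi^2)\}\le(1-\chi^2/2)\Delta^2.\qquad∎$$

### A.6 Proof of Proposition 4.3

Let $b_*\in\mathcal B$ be within $\tau$ of $\beta$, and put

$$H=\{i\in G:|x_i^T(\beta-b_*)|\le A\tau\}.$$

Then $H\subseteq S_{b_*}$, and $|H|\ge(1-\delta)|G|$ by (4.2).

Write $f_i=w\{b:i\in S_b\}$. The average of $f_i$ over $H$ exceeds $\pi_2$. Otherwise Lemma 3.1, with $g_i=\mathbf 1\{i\in S_{b_*}\}$, would show that moving mass $\theta_0$ to $b_*$ improves the objective by at least $\gamma\theta_0$.

Now suppose $\|b-\beta\|>\tau_1$. Every $i\in G\cap S_b$ satisfies

$$|x_i^T(\beta-b)|\le(A+2)\tau<s\|\beta-b\|.$$

By (4.1) and (2.2), $S_b$ contains at most a fraction $\pi_1/(1-\delta)\le\pi_2-\zeta$ of $H$. It follows that the ball of radius $\tau_1$ around $\beta$ has $w$-mass at least $\zeta$.

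Since $\tau\le\tau_1$, the point $b_*$ is heavy. By maximality, some output is within $4\tau_1$ of $b_*$, hence within $5\tau_1$ of $\beta$. The balls of radius $2\tau_1$ around the outputs are disjoint, and each has mass at least $\zeta$. So there are at most $1/\zeta$ outputs. ∎

### A.7 Proof of Theorem 4.4

We work on the event of Proposition 4.1. We show that, at the start of each round, $\mathcal L$ consists of at most $1/\zeta$ vectors, all $k$-sparse, one of which is within $R$ of $\beta$. This holds initially.

One call of Step multiplies $k+\|b\|_0$ by at most $2+\chi^{-2}$. So this quantity stays at most $\bar k$ throughout the round.

Suppose the distance $\Delta$ from $\beta$ to the current $\mathcal B$ lies in $(\omega R,R]$. Then $\Delta\ge8\sigma/s$, and $\mathcal G$ contains a point of $[\Delta,(1+s/8A)\Delta]$. By Proposition 4.2, the next repetition multiplies the distance by at most $(1-\chi^2/2)^{1/2}$. The distance never increases, so after $h$ repetitions it is at most $\omega R$.

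Truncation gives a nearest $k$-sparse vector, so it at most doubles the distance to $\beta$. Proposition 4.3 with $\tau=2\omega R$ then gives at most $1/\zeta$ vectors, one within

$$10(A+2)\omega R/s=R/2$$

of $\beta$. This proves the invariant. At termination, $R<8\sigma/(s\omega)=160(A+2)\sigma/s^2$.

It remains to bound the running time. There are $O(\log(2+R/\sigma))$ rounds. By (A.3), each call of Step returns at most $1/(2\chi^2)$ vectors, so each round makes a constant number of calls.

Problem (2.1) has $p^{O(D)}$ variables, and its feasible set is bounded and has an efficient separation oracle. Within the hyperplane $\widetilde E1=1$, that set contains a ball of radius $p^{-O(D)}$ around the moments of the uniform law on $[-1/(2p),1/(2p)]^p$. The ellipsoid method therefore reaches the required constant accuracy in polynomial time (Grötschel et al., 1988). The same applies to the concave maximization over the simplex in Prune. The remaining operations are sorting and standard linear algebra. ∎

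### A.8 Proof of Theorem 4.5

Take $\alpha=\rho=1-\epsilon$ and $\pi_0=Q_0/\alpha$. Then $\pi_0<\alpha$, because $Q_0<1-2\epsilon\le\alpha^2$. Theorem 4.4 gives a list of $k$-sparse vectors containing some $b_*$ with $\|b_*-\beta\|\le C_1\sigma$.

Put $\eta_1=(1-2\epsilon-Q_0)/3$. As in Section A.4, there is $A_1=A_1(K,\eta_1)$ such that the following hold with probability at least $1-1/p$, for all $2k$-sparse unit vectors $v$:

- at most $\eta_1n$ clean points have $|v^Tx_i|>A_1$;
- at most $(Q_0+\eta_1)n$ clean points have $|v^Tx_i|\le s$.

Let $\tau=(A_1C_1+1)\sigma$. Return the member of the list with the largest number of absolute residuals at most $\tau$.

For $b_*$, this number is at least $(1-\epsilon-\eta_1)n$. For any $b$ with $\|b-\beta\|>(\tau+\sigma)/s$, it is at most $(\epsilon+Q_0+\eta_1)n$, which is smaller. The returned vector is therefore within $(\tau+\sigma)/s$ of $\beta$. ∎
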